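\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\II}{\mathcal I}
\newcommand{\BB}{\mathfrak B}
\newcommand{\bb}{\mathfrak b}
\newcommand{\mm}{\mathfrak m}
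\newcommand{\cV}{\check{\mathbf V}}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\phibar}{\bar\phi}
\newcommand{\ladm}{\mathrm{l.adm}}
\newcommand{\Rps}{R^{\mathrm{ps}}_{\phibar}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title{On the $p$-adic Bernstein centre of $\SL_2(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we determine the blocks of locally admissible representations of
$\SL_2(\Qp)$ on $p$-power torsion modules. The centre of a block is the deformation ring of a
$\PGL_2$-valued pseudocharacter, with exactly one exception, which occurs for $p=2$. We also
describe the category of Banach space representations with a given irreducible parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, put $H=\SL_2(\Qp)$ and write $\Gamma$ for the absolute Galois group of $\Qp$.
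Our coefficients are a finite extension $L$ of $\Qp$ containing the $4p$-th roots of unity, its
ring of integers $\OO$ and its residue field $k$. Let $\Mod^{\ladm}_H(\OO)$ be the category of
smooth locally admissible representations of $H$ on $\OO$-torsion modules.

Let $\phibar:\Gamma\to\PGL_2(k)$ be continuous and completely reducible. After enlarging $L$ it
lifts to a semisimple representation $\rhobar$, normalized as in \S\ref{normalized}, to which
corresponds a block $\BB(\rhobar)$ of irreducible representations of $\GL_2(\Qp)$. Let
$\bb(\phibar)$ be the set of irreducible constituents of their restrictions to $H$. Let $\Rps$ be
the universal deformation ring of the $\PGL_2$-pseudocharacter of $\phibar$, in the sense of
V.~Lafforgue \cite{laf}. Our main result is the following.

\begin{thm}\label{main}
The set $\bb(\phibar)$ is a block. The centre $Z_{\phibar}$ of the corresponding direct factor of
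$\Mod^{\ladm}_H(\OO)$ is $\OO$-torsion free, and there is a natural isomorphism
$$\Rps[1/p]\cong Z_{\phibar}[1/p].$$
\begin{itemize}
\item[(i)] If $p>2$, or if $\phibar$ is non-trivial, then it is induced by an isomorphism
$\Rps\cong Z_{\phibar}$.
\item[(ii)] If $p=2$ and $\phibar$ is trivial, then the element of $Z_{\phibar}$ given by
$-1\in H$ does not lie in the image of $\Rps$.
\end{itemize}
\end{thm}

Every absolutely irreducible admissible $k$-representation of $H$ lies in one of these blocks
after enlarging $L$, and $\bb(\phibar)$ determines $\phibar$ up to conjugacy over $\bar k$. So the
theorem accounts for all blocks.

For $\GL_2(\Qp)$ with a fixed central character the centre was identified with a
pseudodeformation ring by Pa\v{s}k\={u}nas, in \cite{cmf} for $p\ge5$ and in \cite{two} for the
generic blocks at $p=2,3$. Pa\v{s}k\={u}nas--Tung \cite{PT} treated the remaining blocks up to
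$p$-power torsion. These results are the input to our proof. Deformation rings of
pseudocharacters exist for all reductive groups, see \cite{BHKT}, \cite{quast}, and one may ask
whether they are the $p$-adic Bernstein centres of other groups. As far as we know, this question
was open for $\SL_2(\Qp)$ at every prime. Theorem \ref{main} answers it. Part (ii) shows that the
answer can be negative when $p$ divides the order of the fundamental group of the dual group. In
that one case we identify $Z_{\phibar}$ with a ring of invariants (Proposition \ref{centre}), but
we do not give an integral description of it in Galois terms.

Earlier work on $H$ concerns individual representations. Abdellatif \cite{abd} classified the
irreducible ones modulo $p$, and Nadimpalli \cite{nad} computed extensions between supersingular
ones for $p\ge5$. The closest work is that of Ban--Strauch \cite{BS}, who decomposed the
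restriction to $H$ of an irreducible unitary Banach space representation of $\GL_2(\Qp)$. Our
second result describes the whole category in which these constituents lie.

Let $\rho$ be an absolutely irreducible $2$-dimensional representation of $\Gamma$, either over
$L$, or over $k$ with $p>2$. Let $\phi$ be its projectivization, $S$ the centralizer of $\phi$ in
$\PGL_2$, and $\widetilde S$ the preimage of $S$ in $\SL_2$. Then $S$ has order $1$, $2$ or $4$,
and it acts on the ring $R_\rho$ of deformations of $\rho$ with fixed determinant. By a
\emph{genuine module} we mean an $R_\rho$-module with a semilinear action of $\widetilde S$ in
which $-1$ acts as $-1$. If $\rho$ is defined over $L$, we say that an admissible unitary Banach
space representation of $H$ \emph{has parameter $\phi$} if its reduction lies in the block
attached to the reduction of $\phi$, and it is killed by a power of the maximal ideal of
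$Z_{\phibar}[1/p]$ defined by $\phi$.

\begin{thm}\label{genuine}
Assume that $L$ is sufficiently large.
\begin{itemize}
\item[(i)] If $\rho$ is defined over $L$, then the category of admissible unitary Banach space
representations of $H$ of finite length with parameter $\phi$ is anti-equivalent to the category
of genuine modules of finite length.
\item[(ii)] If $\rho$ is defined over $k$ and $p>2$, then the factor of $\Mod^{\ladm}_H(\OO)$
corresponding to $\bb(\phi)$ is anti-equivalent to the category of pseudocompact genuine modules.
\end{itemize}
\end{thm}

\begin{cor}\label{ext}
In case (i), if $|S|=1$ or $4$ then there is one irreducible object $\Pi$, and
$\dim\Ext^1_H(\Pi,\Pi)=3$. If $|S|=2$ then there are two, $\Pi_1$ and $\Pi_2$, and
$\dim\Ext^1_H(\Pi_i,\Pi_j)$ equals $1$ for $i=j$ and $2$ for $i\ne j$.
\end{cor}

The count of irreducible objects is due to Ban--Strauch. The corollary shows that the members of
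a $p$-adic packet are linked by extensions. For smooth complex representations the members of a
supercuspidal packet lie in different Bernstein components.

\begin{cor}\label{rings}
If $p\ge5$ then the centre of a supersingular block of $H$ is isomorphic to
$\OO\br{a,b,c,e}/(bc-e^2)$ if $|S|=2$, and to $\OO\br{a,b,c,e}/(abc-e^2)$ if $|S|=4$.
\end{cor}

\subsection{Outline of the paper}
As in the classical theory of Labesse--Langlands \cite{LL}, we compare $H$ with $\GL_2(\Qp)$ by
means of twists. We show that both rings in Theorem \ref{main} are, up to the stated exception,
the invariants of a finite group $X$ of twists in one ring $\RR$.

\subsubsection{Galois part}
A projective representation of $\Gamma$ over an algebraically closed field lifts to $\GL_2$ by a
theorem of Tate. We need to lift a projective pseudocharacter over a ring, and such a
pseudocharacter need not come from a representation. In \S\ref{main_galois} we lift it on a free
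group, impose the relations which make the kernel act by scalars, and use a grading to see that
the coefficient ring is unaffected. This requires one trace to be invertible, which is the source
of the exception.

\subsubsection{Automorphic part}
The centre for $H$ could be larger than the invariants in the centre for $\GL_2(\Qp)$: a natural
transformation from the identity functor to a non-trivial twist would give an extra element. Such
an element is supported on the locus where $\rho\cong\rho\otimes\eta$. We rule it out in
\S\ref{capture} using the density of locally algebraic vectors of a fixed type, the method of
capture of Colmez--Dospinescu--Pa\v{s}k\={u}nas \cite{CDP}, in the version with a central
character given in \cite{two}. For $p=2$ the two central characters of $H$ are congruent, and the
results for them have to be glued, see \S\ref{twists}.

\section{Galois part}

\subsection{Pseudocharacters}\label{pseudo}
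A \emph{pseudorepresentation} of a group $\Sigma$ over a commutative $\OO$-algebra $A$ is a
$2$-dimensional determinant in the sense of \cite{che}. It is a pair $(t,d)$, where
$d:\Sigma\to A^\times$ is a character and $t:\Sigma\to A$ is a class function with $t(1)=2$ and
\begin{equation}\label{identity}
t(g)t(h)=t(gh)+d(h)t(gh^{-1}).
\end{equation}
Its twist by a character $\eta$ is $(\eta t,\eta^2d)$.

Let $\II_n=\OO[\GL_2^n]^{\GL_2}$. Rescaling the $n$ matrices grades this ring by $\ZZ^n$, and the
part of degree zero is $\II_n^0=\OO[\PGL_2^n]^{\PGL_2}$. By Donkin \cite{donkin}, $\II_n$ is
generated by finitely many traces and determinants of words. By \eqref{identity} it is spanned by
the functions $\det(v)$ and $\det(v)\tr(w)$, with $v,w$ in the free group on $n$ letters. Hence
\begin{equation}\label{span}
\II_n^0\text{ is spanned by $1$ and the $\det(v)\tr(w)$ with $v^2w$ a product of commutators.}
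\end{equation}

A \emph{projective pseudocharacter} $\Theta$ assigns to every $f\in\II_n^0$ a function
$\Theta(f):\Sigma^n\to A$. The assignment is required to be an $\OO$-algebra homomorphism for each
$n$ and to be compatible with substituting words for the variables. By \cite{EM} a
pseudorepresentation defines such an assignment on all of $\II_n$. We denote its restriction to
the $\II_n^0$ by $\pr(t,d)$. It does not change under twisting. Over an algebraically closed
field, a completely reducible homomorphism to $\PGL_2$ is determined up to conjugacy by its
pseudocharacter \cite[Thm.~4.5]{BHKT}.

The group $\Gamma$ is topologically finitely generated. The continuous deformations of the
pseudocharacter of $\phibar$ are therefore represented by a complete local noetherian
$\OO$-algebra $\Rps$, which is topologically generated by the values of the universal
pseudocharacter $\Theta$, see \cite{quast}.

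\subsection{Normalized deformations}\label{normalized}
We identify characters of $\Gamma$ and of $\Qp^\times$ by class field theory, in such a way that
the cyclotomic character is $\varepsilon(x)=x|x|$. Write $\Qp^\times=\mu\times Z_0$, where $\mu$
is the group of roots of unity and $Z_0=p^{\ZZ}(1+2p\Zp)$. Put
$$\Delta=\Qp^\times/Z_0^2,\qquad X=\Hom(\Delta,\OO^\times).$$
Thus $\Delta\cong\mu\times\ZZ/2$ for $p>2$ and $\Delta\cong(\ZZ/2)^3$ for $p=2$, and
$|X|=|\Delta|$. Let $\deg:\Gamma\to\Delta$ be the natural surjection.

We call a continuous pseudorepresentation of $\Gamma$ \emph{normalized} if $d\varepsilon^{-1}$ is
trivial on $Z_0$. Twisting by $X$ preserves this condition. Tate's theorem says that
\begin{equation}\label{tate}
H^2(\Gamma,\QQ/\ZZ)=0,
\end{equation}
see \cite[\S6]{serre}. So after enlarging $L$ we may lift $\phibar$ to a normalized $\rhobar$,
which is a direct sum of absolutely irreducible representations. It is unique up to twisting by
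$X$. We call $\phibar$ \emph{exceptional} if $p=2$ and $\phibar$ is trivial.

For each of the distinct twists of $\rhobar$ by $X$, take the ring of normalized deformations of
its pseudorepresentation. Let $\RR$ be the product of these rings, and let $(t,d)$ be the
tautological pseudorepresentation over $\RR$. The group $X$ acts on $\RR$ by twisting.

For $\delta\in\Delta$ let $\RR_\delta$ be the closed $\OO$-span of the elements $d(v)$ with
$\deg v^2=\delta$ and $d(v)t(w)$ with $\deg v^2w=\delta$. The values of $t$ and $d$ topologically
generate each local factor of $\RR$ and distinguish its maximal ideals. Hence \eqref{identity}
gives $\RR=\sum_\delta\RR_\delta$. Since $\eta\in X$ acts on $\RR_\delta$ by $\eta(\delta)$, we
obtain
\begin{equation}\label{invariants}
\RR_1[1/p]=\RR[1/p]^X,\qquad\text{and}\quad\RR_1=\RR^X\text{ if $\RR$ is $\OO$-torsion free.}
\end{equation}

\begin{lem}\label{flat}
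If $\phibar$ is not exceptional then $\RR$ is $\OO$-torsion free.
\end{lem}

\begin{proof}
Let $R$ be the local factor attached to $\rhobar$. If $\rhobar$ is scalar then $p>2$, and $R$ is
a power series ring over $\OO$ by \cite[\S9]{cmf}. In the other cases let $R^\square$ be the ring
of normalized framed deformations of $\rhobar$. The full framed deformation ring is flat over the
deformation ring of $\det\rhobar$ by \cite[Thm.~1.2]{BIP}. The normalized quotient of the latter
is $\OO$ or $\OO[\ZZ/2]$, so $R^\square$ is $\OO$-torsion free. It suffices to show that
$R\to R^\square$ is injective.

If $\rhobar$ is irreducible, this follows from \cite[Thm.~2.22]{che}. If $\rhobar$ is a sum of two
distinct characters, then the universal Cayley--Hamilton algebra is a generalized matrix algebra
$\bigl(\begin{smallmatrix}R&B_1\\B_{-1}&R\end{smallmatrix}\bigr)$ with $B_1B_{-1}\subset\mm_R$,
by the same theorem. It is finite over $R$ by \cite[Prop.~3.6]{WE}. By \cite[\S1.3]{BC} there is a
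commutative graded algebra $B=\bigoplus_{i\in\ZZ}B_i$ with $B_0=R$, generated by $B_{\pm1}$, such
that the generalized matrix algebra maps to $M_2(B)$. Put
$\mathfrak n=\mm_R\oplus\bigoplus_{i\ne0}B_i$. The $\mathfrak n$-adic completion $\widehat B$
carries a normalized lift of $\rhobar$, so $R\to\widehat B$ factors through $R^\square$. This map
is injective because $\mathfrak n^{2j}\cap R\subset\mm_R^j$.
\end{proof}

\subsection{Main Galois result}\label{main_galois}
The pseudocharacter $\pr(t,d)$ defines a map $\Rps\to\RR$. Its image lies in $\RR_1$ by
\eqref{span}. Fix $\gamma\in\Gamma$ and put
$$s=\Theta(\tr^2/\det)(\gamma)\in\Rps.$$

\begin{lem}\label{cokernel}
The cokernel of $\Rps\to\RR_1$ is killed by $s$.
\end{lem}

\begin{proof}
The image is closed. Suppose that $\deg v^2w=1$. Then $v^2w=z^2y$, where $z$ maps into the closure
of $Z_0$ in $\Gamma^{\mathrm{ab}}$ and $y$ is a limit of products of commutators. Since
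$d(z)=\varepsilon(z)$, we have
$$d(v)t(w)=\varepsilon(z)\,d(vz^{-1})\,t(v^{-2}z^2y).$$
If $y$ is a product of commutators, this is $\varepsilon(z)$ times a value of $\pr(t,d)$. By
continuity it lies in the image for all $y$. If $\deg v^2=1$ then \eqref{identity} gives
$$s\,d(v)=d(v\gamma^{-1})t(\gamma^2)+d(v)t(1),$$
and both terms are of the kind just considered.
\end{proof}

\begin{lem}\label{kernel}
The kernel of $\Rps\to\RR$ is killed by a power of $s$.
\end{lem}

\begin{proof}
We construct a normalized lift of $\Theta$ over a ring containing $\Rps[1/s]$.

\emph{Step 1: a lift on a free group.}
Choose $n$ topological generators of $\Gamma$. Let $\Phi$ be the free group on $x_1,\dots,x_n$,
let $\widehat\Phi$ be its profinite completion, and let $N$ be the kernel of
$\widehat\Phi\to\Gamma$. Put $\overline\II_n=\II_n/(\det x_i-1)_i$, a ring graded by
$(\ZZ/2)^n$. The $\det x_i$ are homogeneous units whose degrees form a basis of $2\ZZ^n$, so the
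part of degree zero of $\overline\II_n$ is again $\II_n^0$. The ring $\overline\II_n$ is finite
over $\II_n^0$, and it is spanned by $1$ and the traces of words.

Evaluating $\Theta$ at the generators gives a map $\II_n^0\to\Rps$. Let
$$B=\Rps\otimes_{\II_n^0}\overline\II_n.$$
This is a finite graded $\Rps$-algebra, whose part of degree zero is $\Rps$. It carries a
pseudorepresentation $(T,1)$ of $\Phi$, and $\pr(T,1)$ is the pull-back of $\Theta$. For a finite
quotient $B'$ of $B$, the Cayley--Hamilton quotient of $B'[\Phi]$ is spanned by the
$x_1^{e_1}\cdots x_n^{e_n}$ with $e_i\in\{0,1\}$, so it is finite. Therefore $T$ extends
continuously to $\widehat\Phi$, and $\pr(T,1)$ is still the pull-back of $\Theta$. The element
$T(g)$ is homogeneous, and its degree is the image of $g$ in $(\ZZ/2)^n$.

\emph{Step 2: the relations.}
Let $J\subset B$ be the ideal generated by the homogeneous elements
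\begin{equation}\label{relations}
T(rg)T(h)-T(g)T(rh),\qquad T(rg)T(rh)-T(g)T(h),
\end{equation}
for $r\in N$ and $g,h\in\widehat\Phi$. We claim that $J\cap\Rps=0$.

It is enough to show that the product of one of the elements \eqref{relations} with $1$, or with
some $T(w)$, vanishes whenever it has degree zero. The condition on the degree says that $h=h_0v$,
where $h_0$ is $rg$, $g$, $rgw$ or $gw$, according to the case, and $v$ is a limit of products of
squares. By continuity we may assume that $v=v_1^2\cdots v_l^2$. Substitute $h_0v_1^2\cdots v_l^2$
for $h$, and regard $r,g,w,v_1,\dots,v_l$ as variables. The product then has even degree in every
variable, so it is a value of $\Theta(f)$ for some $f\in\II^0_{l+3}$. Such a value depends only on
the images of the arguments in $\Gamma$. We may therefore replace $r$ by $1$, and then both
expressions in \eqref{relations} vanish. This proves the claim.

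\emph{Step 3: descent to $\Gamma$.}
By the claim, $B_1=(B/J)[1/s]$ contains $\Rps[1/s]$. Let $\tilde\gamma\in\widehat\Phi$ lift
$\gamma$. Then $T(\tilde\gamma)^2=s$, so for $r\in N$ we may define
$u(r)=T(r\tilde\gamma)/T(\tilde\gamma)\in B_1$. The relations \eqref{relations} give
$$T(rg)=u(r)T(g),\qquad u(r)^2=1.$$
It follows that $u$ is a homomorphism, invariant under conjugation by $\widehat\Phi$. Its kernel
is closed, because every ideal of $B$ is closed. Thus $u$ factors through the quotient $C$ of $N$
by the closure of $N^2[N,\widehat\Phi]$. The group $C$ is finite, since
$H^1(\widehat\Phi,\ZZ/2)$ and $H^2(\Gamma,\ZZ/2)$ are finite.

Embed $C$ in some $(\QQ/\ZZ)^m$, which we write multiplicatively. By \eqref{tate} the map $N\to C$
extends to a continuous homomorphism $\xi:\widehat\Phi\to(\QQ/\ZZ)^m$. Its square factors through
$\Gamma$, and the restriction of $\xi^2$ to $Z_0\cong\ZZ\times\Zp$ has a continuous square root.
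After multiplying $\xi$ by a character of $\Gamma$ we may thus assume that $\xi^2$ is trivial on
$Z_0$. Let $C'$ be the finite image of $\xi$. Choose a finite extension $\OO'$ of $\OO$ and a
continuous character $\lambda:\Gamma\to\OO'^\times$ with $\lambda^2=\varepsilon$ on $Z_0$. The ring
$$B_2=B_1\otimes_{\OO[C]}\OO'[C']$$
is free over $B_1$, so it contains $\Rps[1/s]$. The twist of $(T,1)$ by $\lambda\xi^{-1}$ factors
through $\Gamma$. It takes values in the image $B_3$ of $B\otimes_\OO\OO'[C']$ in $B_2$, which is
finite over $\Rps$. It is continuous and normalized, and its projective pseudocharacter is
$\Theta$.

Modulo a maximal ideal of $B_3$ we obtain a normalized semisimple representation with the same
projective pseudocharacter as $\rhobar$. It is therefore a twist of $\rhobar$ by an element of
$X$. Hence the map $\Rps\to B_3\subset B_2$ factors through $\RR$, and the lemma follows.
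\end{proof}

\begin{prop}\label{galois}
We have $\Rps[1/p]\cong\RR[1/p]^X$. If $\phibar$ is not exceptional then $\Rps\cong\RR^X$.
\end{prop}

\begin{proof}
For $\gamma=1$ we have $s=4$, so the first assertion follows from Lemmas \ref{cokernel},
\ref{kernel} and \eqref{invariants}. If $\phibar$ is not exceptional then $\tr\rhobar$ is not
identically zero, and we may choose $\gamma$ so that $s$ is a unit. Then $\Rps\cong\RR_1$, and
$\RR_1=\RR^X$ by Lemma \ref{flat}.
\end{proof}

\subsection{The exceptional parameter}
If $p=2$ we put $c=(d\varepsilon^{-1})(-1)\in\RR$. Then $c^2=1$, and the two quotients
$\RR/(c\mp1)$ are deformation rings with a fixed determinant.

\begin{lem}\label{sign}
If $\phibar$ is exceptional then $c$ is not in the image of $\Rps$ in $\RR[1/2]$.
\end{lem}

\begin{proof}
Let $A=\OO[y]/(y^2-1)$, and let $\theta:\QQ_2^\times\to A^\times$ be trivial on $Z_0$ with
$\theta(-1)=y$. The representation $\theta\oplus\varepsilon$ is a normalized lift of the trivial
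representation. It gives a map $\RR\to A$ sending $c$ to $y$. If $v^2w$ is a product of
commutators then $d(v)t(w)$ is sent to
$$\theta(v)\bigl(\varepsilon(v)+\varepsilon(v)^{-1}\bigr)\in2A.$$
By \eqref{span} the image of $\Rps$ in $A$ lies in $\OO+2A$. This subring does not contain $y$.
Since $A$ is $\OO$-torsion free, the assertion follows.
\end{proof}

\section{Automorphic part}

\subsection{Results for $\GL_2(\Qp)$}\label{recall}
Let $\zeta:\Qp^\times\to\OO^\times$ be a character with $\zeta\varepsilon$ lifting
$\det\rhobar$. The blocks of $\GL_2(\Qp)$ containing an absolutely irreducible representation
were determined in \cite{blocks}. They are indexed by semisimple Galois representations,
compatibly with twisting. Consider the Pontryagin duals of the locally admissible representations
with central character $\zeta$ and constituents in $\BB(\rhobar)$. Let $P^\zeta$ be a projective
generator of this category with cosocle of finite length, and let $E^\zeta=\End(P^\zeta)$. By
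\cite{gabriel} the category is equivalent to that of pseudocompact $E^\zeta$-modules, and its
centre is the centre $Z(E^\zeta)$ of $E^\zeta$.

Let $R^\zeta$ be the pseudodeformation ring of $\rhobar$ with determinant $\zeta\varepsilon$. Let
$\cV$ be Colmez's functor \cite{colmez}, normalized as in \cite{cmf}. Banach space representations
will always be admissible and unitary. An absolutely irreducible one is \emph{ordinary} if it is a
subquotient of a continuous induction
$I(\delta_1,\delta_2)=\Ind(\delta_1\otimes\delta_2\varepsilon^{-1})$ from the upper triangular
subgroup. We use the following known results.

\begin{itemize}
\item[(G1)] There is a homomorphism $R^\zeta\to Z(E^\zeta)$, over which $E^\zeta$ is finite. It is
surjective if $p>2$. For all $p$ it induces an isomorphism of reduced rings after inverting $p$.
See \cite{cmf}, \cite[\S1]{PT}.
\item[(G2)] If $p=2$ and $\rhobar$ is not scalar, then this homomorphism is an isomorphism. In
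this case $\cV$ is faithful on the block, and $t(g)$ acts on its values as $g+d(g)g^{-1}$. See
\cite[Thm.~1.3, \S2.2]{two}.
\item[(G3)] The functor $\cV$ induces a bijection, compatible with twisting, between absolutely
irreducible non-ordinary $\Pi$ and absolutely irreducible $2$-dimensional representations of
$\Gamma$ \cite[Thm.~1.1]{CDP}. The ring $R^\zeta$ acts on such a $\Pi$ through the
pseudorepresentation of $\cV(\Pi)$. It acts on the subquotients of $I(\delta_1,\delta_2)$ through
that of $\delta_1\oplus\delta_2$ \cite[\S6]{PT}.
\item[(G4)] Banach space representations of finite length in the block are anti-equivalent to
$E^\zeta[1/p]$-modules of finite length, by applying $\Hom(P^\zeta,-)[1/p]$ to the dual of a unit
ball. If $\rho$ is absolutely irreducible over $L$, then the completion of $E^\zeta[1/p]$ at
$\rho$ is a matrix algebra over $R_\rho$. See \cite[\S4]{cmf}, \cite[\S6]{PT}. If $\rhobar$ is
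irreducible then $E^\zeta$ is a matrix algebra over $R^\zeta=R_{\rhobar}$
\cite[Thm.~1.2]{two}.
\item[(G5)] As a compact module for $K=\GL_2(\Zp)$ with fixed central character, $P^\zeta$ is
projective \cite{EP}, \cite[Cor.~5.3]{bm}. In particular $E^\zeta$ is $\OO$-torsion free.
\end{itemize}

\subsection{Restriction to $\SL_2(\Qp)$}\label{restriction}
Put $G=\GL_2(\Qp)/Z_0$. Its centre is $\mu$. It contains $H$ as an open normal subgroup, and the
determinant identifies $G/H$ with $\Delta$. We view the elements of $X$ as characters of $G$.

Finitely generated admissible representations of $G$ have finite length
\cite[Thm.~2.3.8]{ord}. By induction and Clifford theory the same is true for $H$. So
$\Mod^{\ladm}_G(\OO)$ and $\Mod^{\ladm}_H(\OO)$ are locally finite, and the theory of
\cite{gabriel} applies to both. The next argument is the amalgam construction used in \cite{EP}.

\begin{lem}\label{divisible}
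Injective objects of $\Mod^{\ladm}_H(\OO)$ are $p$-divisible.
\end{lem}

\begin{proof}
It suffices to embed every admissible $V$ of finite length in a $p$-divisible admissible
representation. Write $H=K_0*_IK_1$, where $K_0,K_1$ are maximal compact subgroups meeting in an
Iwahori subgroup $I$. Choose surjections $\OO\br{K_i}^m\to V^\vee$ with the same $m$. Both sources
are free of rank $m(p+1)$ over $\OO\br I$. Each is the direct sum of a projective envelope of
$V^\vee$ and a complement mapping to zero. The two complements are isomorphic by the
Krull--Schmidt theorem. Hence the sources are isomorphic as $\OO\br I$-modules over $V^\vee$. The
actions of $K_0$ and $K_1$ then define an action of $H$ on $\OO\br{K_0}^m$, and the Pontryagin
dual is the required representation.
\end{proof}

Each $\BB(\rhobar\otimes\eta)$ is a block of $G$, since a non-split extension of two
non-isomorphic irreducible representations has a central character. Let $\BB$ be the union of
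these blocks for $\eta\in X$, and write $\bb=\bb(\phibar)$.

If $\pi$ is irreducible then the constituents of $\Ind_H^G\pi\cong\pi\otimes k[\Delta]$ are the
twists of $\pi$ by $X$. So two irreducible representations of $G$ have a common constituent on $H$
only if they are twists of each other. Thus induction and restriction match $\bb$ with $\BB$, and
they match the complements. In particular $\bb$ determines $\phibar$. Every representation of $H$
embeds in its induction to $G$, so $\bb$ is a union of blocks. We let $Z_{\phibar}$ be the centre
of the corresponding factor of $\Mod^{\ladm}_H(\OO)$.

Let $P_1$ be a projective envelope of $\bigoplus_{\tau\in\bb}\tau^\vee$ in the dual category, and
put
$$P=\Ind_H^GP_1=\bigoplus_{\delta\in\Delta}P_\delta,\qquad E=\End_G(P),\qquad\cZ=Z(E).$$
Then $P$ is a projective generator for $\BB$ with cosocle of finite length, so $\cZ$ is the centre
of the factor of $\Mod^{\ladm}_G(\OO)$ corresponding to $\BB$. By Lemma \ref{divisible}, $P$ and
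$E$ are $\OO$-torsion free. Frobenius reciprocity gives a grading
$$E=\bigoplus_{\delta\in\Delta}E_\delta,\qquad E_\delta=\Hom_H(P_1,P_\delta),$$
and $Z_{\phibar}=Z(E_1)$. Since $\bb$ is stable under conjugation by $G$, every $P_\delta$ is
isomorphic to $P_1$. So every $E_\delta$ contains a unit of $E$.

The grading of $P$ gives compatible isomorphisms $P\cong P\otimes\eta$ for $\eta\in X$. Through
them twisting defines an action of $X$ on $E$, in which $\eta$ acts on $E_\delta$ by
$\eta(\delta)^{\pm1}$. The sign is a matter of convention and will play no role. In particular
$E^X=E_1$.

\subsection{Twists and central characters}\label{twists}
For a character $\zeta$ of $\mu$, the quotient of $P$ with central character $\zeta^{-1}$ is a
projective generator with this central character. Its endomorphism ring is the corresponding
quotient of $E$. So $E[1/p]$ is a product of rings $E^\zeta[1/p]$ as in \S\ref{recall}, and (G1)
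gives an isomorphism
$$\iota:\RR[1/p]\xrightarrow{\ \cong\ }\cZ[1/p].$$
If $p=2$ then $\iota(c)$ is the element given by $-1\in H$, which we also denote by $c$.

\begin{lem}\label{equivariant}
The isomorphism $\iota$ is $X$-equivariant.
\end{lem}

\begin{proof}
The ring $\cZ[1/p]$ is reduced and Jacobson. So it is enough to compare $\iota\circ\eta$ and
$\eta\circ\iota$ modulo each maximal ideal. Since $E[1/p]$ is finite over its centre, (G4) shows
that every maximal ideal kills an irreducible Banach space representation $\Pi$. After extending
scalars we may take $\Pi$ absolutely irreducible. The assertion then says that the
pseudorepresentation attached to $\Pi\otimes\eta$ is the twist of that attached to $\Pi$. This
holds by (G3).
\end{proof}

\begin{lem}\label{integral}
If $\phibar$ is not exceptional then $\iota$ induces an isomorphism $\RR\cong\cZ$.
\end{lem}

\begin{proof}
If $p>2$ then $|\mu|$ is invertible, so $E$ itself is a product of rings $E^\zeta$. The assertion
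follows from (G1) and Lemma \ref{flat}.

Let $p=2$. For $B=E$ or $B=\RR$ put $B^\pm=B/(c\mp1)$ and $\overline B=B/(c-1,2)$. The map
$B\to B^+\times_{\overline B}B^-$ is surjective, and its kernel is killed by $2$. Since both rings
are $\OO$-torsion free, it is bijective. By (G2) we have isomorphisms $\RR^\pm\cong Z(E^\pm)$.

They induce the same map $\overline\RR\to\overline E$. Indeed, $\overline E$ acts faithfully on
$\cV(P/(c-1,2)P)$, where both images of $t(g)$ act as $g+d(g)g^{-1}$, and the $t(g)$ topologically
generate $\overline\RR$. This map is injective, because $Z(E^+)\cap2E^+=2Z(E^+)$ by (G5). An
element of $E$ is central if and only if its images in $E^+$ and $E^-$ are. Therefore
$\cZ=\RR^+\times_{\overline\RR}\RR^-=\RR$.
\end{proof}

\subsection{Capture}\label{capture}
For $\eta\in X$ let $I_\eta$ be the ideal of $\RR[1/p]$ generated by the $t(g)$ with
$\eta(g)\ne1$. If a maximal ideal $x$ contains $I_\eta$, then the semisimple representation
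$\rho_x$ attached to $x$ satisfies $\rho_x\cong\rho_x\otimes\eta$.

\begin{prop}\label{no_torsion}
If $\eta\ne1$ then no non-zero element of $E[1/p]$ is killed by $\iota(I_\eta)$.
\end{prop}

\begin{proof}
We may work with one block and one central character $\zeta$. Suppose that $e\in E^\zeta$ is
killed by $I_\eta$. Choose a smooth character $\theta$ of $\Zp^\times$, of order $p$ if $p>2$ and
of order $8$ if $p=2$. Then $\chi=\zeta\theta^{-2}$ satisfies $\chi^2\ne1$. Let $\tau$ be the
$K$-type of the smooth principal series whose inducing character restricts to
$\chi\otimes\mathbf 1$ on the diagonal matrices in $K$. Consider the representations
$$V=\tau\otimes\Sym^{2a}L^2\otimes{\det}^{-a}\otimes(\theta\nu)\circ\det,
\qquad a\ge0,\quad\nu^2=1.$$
It is shown in the proof of \cite[Prop.~2.7]{two} that this family captures every projective
compact $K$-module with the given central character. By (G5) this means that the continuous
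$K$-equivariant maps $P^\zeta\to V^*$ have no common kernel. So it suffices to show that $e$ kills
$\Hom^{\mathrm{cont}}_K(P^\zeta,V^*)$ for each $V$.

By (G1) and \cite[Props.~2.15, 2.22]{bm}, this space is the continuous dual of a finitely
generated $R^\zeta[1/p]$-module $M(V)$. Moreover, if a maximal ideal $x$ lies in the support of
$M(V)$, then $V$ embeds in a Banach space representation of finite length killed by $x$. We claim
that no such $x$ contains $I_\eta$. Granting this, we have $M(V)=I_\eta M(V)$, and so $eM(V)=0$.

Suppose that $x\supset I_\eta$ lies in the support. After extending scalars, $V$ embeds in an
absolutely irreducible $\Pi$ killed by $x$.

If $\Pi$ is non-ordinary then $\Pi\cong\Pi\otimes\eta$ by (G3). By \cite[Thm.~1.3]{CDP} the
locally algebraic vectors of $\Pi$ are of the form $\pi\otimes W$, where $W$ is algebraic and
$\pi$ is the smooth representation attached to $\rho_x$. As $\pi$ contains a twist of $\tau$, it
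is an irreducible principal series, and the ratio of its inducing characters restricts to
$\chi^{\pm1}$ on $\Zp^\times$. But $\pi\cong\pi\otimes\eta$ forces this restriction to have order
at most $2$, a contradiction.

If $\Pi$ is a subquotient of $I(\delta_1,\delta_2)$ then $\rho_x=\delta_1\oplus\delta_2$, so
$\delta_2=\delta_1\eta$. In that case $I(\delta_1,\delta_2)$ is irreducible. Its locally analytic
vectors have a singular infinitesimal character, because $\delta_1$ and $\delta_2$ have the same
weight. So it has no non-zero locally algebraic vectors, which is again a contradiction.
\end{proof}

\subsection{The centre}

\begin{prop}\label{centre}
We have $Z_{\phibar}=\cZ^X$.
\end{prop}

\begin{proof}
Clearly $\cZ^X=\cZ\cap E_1$ is contained in $Z(E_1)=Z_{\phibar}$. Conjugation by homogeneous units
of $E$ defines an action of $\Delta$ on $Z(E_1)$. We have to show that this action is trivial, and
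we may invert $p$ to do so. Let $z\in Z(E_1)[1/p]$ be an eigenvector with character $\eta\ne1$.
Then
$$ez=\eta(\delta)ze\qquad\text{for all }e\in E_\delta[1/p].$$
By Lemma \ref{equivariant} the central element $\iota(t(g))$ is homogeneous of degree
$(\deg g)^{\pm1}$. So it kills $z$ whenever $\eta(g)\ne1$. Proposition \ref{no_torsion} gives
$z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The primitive idempotents of $\cZ$ correspond to the blocks contained in $\BB$, and $X$ permutes
them transitively. Hence $Z_{\phibar}=\cZ^X$ has no non-trivial idempotents, and $\bb$ is a single
block. The ring $Z_{\phibar}$ is $\OO$-torsion free because $E$ is. Propositions \ref{galois},
\ref{centre} and Lemma \ref{equivariant} give
$$\Rps[1/p]\cong\RR[1/p]^X\cong\cZ[1/p]^X=Z_{\phibar}[1/p].$$
Part (i) follows from Proposition \ref{galois} and Lemma \ref{integral}. Part (ii) follows from
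Lemma \ref{sign}.
\end{proof}

\subsection{Irreducible parameters}
Let $\rho$ be as in Theorem \ref{genuine}, and let $\kappa\in\{L,k\}$ be its field of definition.
After enlarging $L$ and twisting, we may assume that $\rho$ is normalized. An element of $S$ is
represented by an isomorphism $\rho\cong\rho\otimes\eta$, where $\eta$ is a character with
$\eta^2=1$. This identifies $S$ with the stabilizer of $\rho$ in $X$, and $S$ acts on $R_\rho$ by
twisting. On the tangent space $H^1(\Gamma,\ad^0\rho)$ this is the action induced by conjugation
on $\ad^0\rho$. If $|S|=4$ then $\widetilde S$ is the quaternion group.

\begin{proof}[Proof of Theorem \ref{genuine}]
Induction identifies representations of $H$ with $\Delta$-graded representations of $G$. In both
cases of the theorem $|\Delta|$ is invertible in the coefficients. So a grading of $\Pi$ is the
same as a compatible family of isomorphisms $\Pi\cong\Pi\otimes\eta$ for $\eta\in X$. The functor
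$\Hom(P,-)$ turns such a family into an action of $X$ which is semilinear over $E$.

In case (i) we use (G4), and note that the maximal ideals of $\RR[1/p]$ above $\phi$ form the
$X$-orbit of $\rho$. In case (ii) the local factors of $\RR$ form one orbit. In both cases we pass
to the component at $\rho$. We find that our category is anti-equivalent to that of
$S$-equivariant modules over a matrix algebra $E_\rho\cong M_m(R_\rho)$. The modules are of finite
length in case (i) and pseudocompact in case (ii).

Let $N=R_\rho^m$ be the indecomposable projective $E_\rho$-module. For each $\eta\in S$ there is
an $\eta$-semilinear automorphism $u_\eta$ of $N$, unique up to $R_\rho^\times$. Write
$u_\eta u_{\eta'}=\alpha(\eta,\eta')u_{\eta\eta'}$. By Morita equivalence, $S$-equivariant
$E_\rho$-modules correspond to $R_\rho$-modules with a semilinear projective action of $S$ with
cocycle $\alpha^{-1}$. The group of principal units of $R_\rho$ is uniquely $2$-divisible, so
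$H^2(S,R_\rho^\times)=H^2(S,\kappa^\times)$. Since we may enlarge $L$, it remains to show that
$\alpha$ and $\widetilde S$ define the same class in $H^2(S,\bar\kappa^\times)$. This group is
trivial if $S$ is cyclic. If $|S|=4$ it has order $2$, and the class of $\widetilde S$ is
non-trivial.

Suppose that $|S|=4$ and that $\alpha$ is trivial. Let $\Pi$ be the irreducible representation of
$G$ attached to $\rho$. Then the isomorphisms $\Pi\cong\Pi\otimes\eta$, for $\eta\in S$, commute
as automorphisms of the underlying space. The $(\varphi,\Gamma)$-modules which Colmez attaches to
$\Pi$ and to $\Pi\otimes\eta$ have the same underlying module, functorially in $\Pi$. So we obtain
commuting automorphisms of this module. Over the period ring in Fontaine's equivalence of
categories, they become unit multiples of the isomorphisms $\rho\cong\rho\otimes\eta$. Those do
not commute, so $\alpha$ is non-trivial. In case (i) this also follows from the main theorem of
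\cite{BS}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{ext} and \ref{rings}]
Assume that $\kappa=L$ or $p\ge5$. Comparing determinants shows that
$\rho\not\cong\rho\otimes\varepsilon$, so $H^0$ and $H^2$ of $\ad^0\rho$ vanish. Apply the local
Euler characteristic formula to each $S$-eigenspace of $\ad^0\rho$. It shows that $R_\rho$ is a
power series ring in three variables, with tangent space isomorphic to $\mathfrak{sl}_2$ as a
representation of $S$. We may choose the variables to be eigenvectors for $S$. If $|S|=2$ their
characters are $\mathbf 1,\mathrm{sgn},\mathrm{sgn}$. If $|S|=4$ they are the three non-trivial
characters.

Let $\kappa=L$. The simple genuine modules are the irreducible representations $\sigma$ of
$\widetilde S$ on which $-1$ acts as $-1$, and
$$\Ext^1(\sigma,\sigma')\cong\Hom_{\widetilde S}(\sigma\otimes\mathfrak{sl}_2,\sigma').$$
For $|S|=1$ or $4$ there is one such $\sigma$, so $\sigma\otimes\mathfrak{sl}_2\cong\sigma^3$. For
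$|S|=2$ there are two such characters, which differ by $\mathrm{sgn}$. The representations with
parameter $\phi$ are closed under extensions, so this proves Corollary \ref{ext}.

Let $\kappa=k$. Then $\rho$ is induced from the unramified quadratic extension of $\Qp$, so
$S\ne1$. By Proposition \ref{centre} and Lemma \ref{integral} the centre is $\RR^X=R_\rho^S$.
Write $R_\rho=\OO\br{x,y,z}$ with the variables chosen above. The invariants are topologically
generated by $x,y^2,z^2,yz$ if $|S|=2$, and by $x^2,y^2,z^2,xyz$ if $|S|=4$. This proves
Corollary \ref{rings}.
\end{proof}

\end{document}
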